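\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ff}{\mathrm{f}}
\newcommand{\sphere}{\widehat{\mathbb{C}}}
\newcommand{\av}[1]{\bigl\langle #1\bigr\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Minimum spanning trees and random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimum spanning tree of a uniform rooted planar map with $n$ edges, with independent edge lengths uniform in $[0,1]$, has length $(\frac{19}{12}-2\log 2)n+o(n)$. With a weight on vertices, we get a closed formula for every mean degree larger than $2$. To our knowledge, these are the first exact analogues of Frieze's $\zeta(3)$ theorem for a two-dimensional model. The proof determines the density of bond percolation clusters for all values of the parameter. This function has exactly one singularity in $(0,1)$, of the type predicted by Kazakov (1989).
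\end{abstract}

\maketitle

\section{Introduction}

Give the edges of a finite connected graph independent lengths, uniform in $[0,1]$. The length $L$ of the minimum spanning tree is one of the basic quantities of probabilistic combinatorial optimization. For the complete graph on $n$ vertices, Frieze~\cite{Frieze} proved that
\[
\lim_{n\to\infty}\E L=\zeta(3).
\]
The fluctuations and the next terms of the expansion have since been found~\cite{Janson,CFIJS}. Exact constants are also known for the hypercube~\cite{Penrose} and for regular graphs of large girth~\cite{BFM}.

In all these cases, the percolation clusters that enter the computation are trees. In two dimensions clusters have many cycles, and the evaluation of the constant has remained an open problem. We know of no closed form for a two-dimensional lattice, nor for the Euclidean model, where the constant is given by a series~\cite{AB}. The difficulty is that one has to integrate the density $\kappa(p)$ of percolation clusters over all $p\in[0,1]$. This function goes back to Sykes and Essam~\cite{SE}, who located percolation thresholds under the hypothesis that it has a unique singularity. For random cubic and quartic planar maps, a matrix model computation led Kazakov~\cite{Kazakov} to a singularity of the form $(p-p_c)^4\log|p-p_c|$.

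In this article, we evaluate the constant for random planar maps. Fix $\nu>0$, and let $\MM_n$ be a rooted planar map with $n$ edges, drawn with probability proportional to $\nu^{\#\text{vertices}}$. Thus $\nu=1$ is the uniform distribution. Let $L_n$ be the length of the minimum spanning tree of $\MM_n$. There is a unique pair of positive numbers $\alpha,\beta$ such that
\begin{equation}\label{eq:ab}
\alpha+\beta=1,\qquad \nu=\frac{\beta^2(1-\alpha^2)}{\alpha^2(1-\beta^2)},
\qquad\text{and we set}\quad \mu=\frac{\beta^2(1+\alpha)}{1-\alpha\beta}.
\end{equation}
The map $\MM_n$ has about $\mu n$ vertices (Remark~\ref{rem:mu}), and $\mu$ takes all values in $(0,1)$.

In Section~\ref{sec:maps} we express the expected number of clusters in terms of two series that count maps with a boundary. In Section~\ref{sec:cubic} we show that these series are governed by a plane cubic, which we parametrize at the radius of convergence. This leads in Section~\ref{sec:main} to an integral formula for $\kappa(p)$. The integral is elliptic, but after a further integration in $p$, a change of variables makes the integrand rational. This computation and the study of $\kappa$ are carried out in Section~\ref{sec:exact}, and give the following theorem.

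\begin{theo}\label{theo:intro}
As $n\to\infty$, the ratio $L_n/n$ converges in $L^1$ to
\begin{equation}\label{eq:constant}
\ell(\nu)=\frac{\mu}{2}+\frac{2}{1-\alpha\beta}\left(\alpha\beta+\frac{\alpha^3\log\alpha-\beta^3\log\beta}{\alpha-\beta}\right),
\end{equation}
where the formula is extended by continuity to $\alpha=\beta$. For uniform maps,
\[
\ell(1)=\frac{19}{12}-2\log 2=0.19703\ldots
\]
The number of percolation clusters per edge converges to the function $\kappa$ given by~\eqref{eq:kappa}. It is analytic on $(0,1)$ except at $p=\beta$, where it has a singularity of type $(p-\beta)^4\log|p-\beta|$.
\end{theo}

Section~\ref{sec:final} contains some consistency checks and indicates what the method leaves open.

\section{Percolated maps and their decomposition}\label{sec:maps}

\subsection{Counting maps}

A \emph{map} is a connected graph embedded in the oriented sphere, up to deformation. Loops and multiple edges are allowed. Our maps are \emph{rooted} at a corner, which determines the root vertex and the root face. The map with one vertex and no edge is included. We write $\vv(\mm),\ee(\mm),\ff(\mm)$ for the numbers of vertices, edges and faces of $\mm$. Throughout the article,
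\[
\delta=\alpha-\beta,\qquad \lambda=\frac1{2(1-\alpha\beta)}=\frac1{1+\alpha^2+\beta^2},\qquad c=\lambda\alpha\beta,
\]
\[
a_c=\lambda^2\beta^2(1-\alpha^2),\qquad b_c=\lambda^2\alpha^2(1-\beta^2),\qquad m_c=2c^3.
\]
With $a=a_ct$ and $b=b_ct$, Euler's relation allows us to write
\[
M(t):=\sum_{\mm}a^{\vv(\mm)}b^{\ff(\mm)}=\sum_{n\ge0}M_nt^{n+2}.
\]
Since $a_c/b_c=\nu$, these weights induce the law of $\MM_n$ on maps with $n$ edges. We use the classical parametrization~\cite{Tutte,Arques}
\begin{equation}\label{eq:arques}
M=rs(1-2r-2s),\qquad r=a+r^2+2rs,\qquad s=b+s^2+2rs,
\end{equation}
where $r,s$ are power series in $a,b$ without constant term. Differentiating~\eqref{eq:arques} gives $dM=s\,da+r\,db$.

\begin{lemma}\label{lem:M}
As $t\uparrow1$, we have $M(t)\to m_c$, $M'(t)=O(1)$ and $M''(t)\to\infty$.
\end{lemma}
\begin{proof}
At $t=1$, the system for $(r,s)$ has the solution $(\lambda\beta^2,\lambda\alpha^2)$. Iterating the system from $(0,0)$ shows that the series $r,s$ converge for $0\le t\le1$, and that $\bar r=\lambda\beta^2-r$ and $\bar s=\lambda\alpha^2-s$ are non-negative there. Adding the two equations with coefficients $\alpha$ and $\beta$, we get
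\[
\alpha\bar r^2+2\bar r\bar s+\beta\bar s^2=(\alpha a_c+\beta b_c)(1-t).
\]
Hence $\bar r+\bar s$ is of order exactly $\sqrt{1-t}$. The lemma follows, since $M'=a_cs+b_cr$ and $M''$ is increasing.
\end{proof}

\subsection{From spanning trees to clusters}

Let $p\in[0,1]$ and $q=1-p$. An edge is \emph{open} if its length is at most $p$, and \emph{closed} otherwise. A \emph{cluster} is a connected component of the graph formed by all vertices and the open edges. Let $K_n(p)$ be the number of clusters of $\MM_n$.

We need one probabilistic input, due to Stufler~\cite{Stufler}. There is a random locally finite infinite map $\MM_\infty$ such that, for every bounded function $\varphi$ of rooted maps that is continuous for the local topology,
\begin{equation}\label{eq:local}
\frac1{2n}\sum_{\gamma\text{ corner of }\MM_n}\varphi(\MM_n,\gamma)\longrightarrow\E\varphi(\MM_\infty)\quad\text{in probability}.
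\end{equation}

\begin{lemma}\label{lem:lln}
There is a continuous function $\kappa$ on $[0,1]$ such that, in $L^1$,
\[
\frac{K_n(p)}n\to\kappa(p)\quad\text{for every }p,\qquad\text{and}\qquad \frac{L_n}n\to\int_0^1\kappa(p)\,dp.
\]
\end{lemma}
\begin{proof}
For a map $\mm$ rooted at $\gamma$, let $d$ be the number of corners at the vertices of the cluster of the root vertex. Let $\varphi(\mm,\gamma)$ be the expectation of $1/d$ over the edge lengths. The ball of radius $j+1$ determines $\varphi$ up to an error $1/j$, so $\varphi$ is bounded and continuous. We have $\E[K_n(p)\mid\MM_n]=\sum_\gamma\varphi(\MM_n,\gamma)$.

Changing the state of one edge changes the number of clusters by at most $1$. By the Efron--Stein inequality, the conditional variance of $K_n(p)$ is thus at most $n$. Since $K_n(p)\le n+1$, the first limit follows from~\eqref{eq:local}, with $\kappa(p)=2\E\varphi(\MM_\infty)$. The same observation shows that $\kappa$ is $1$-Lipschitz.

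By Kruskal's algorithm, the minimum spanning tree has $K_n(p)-1$ edges of length larger than $p$. Hence $L_n=\int_0^1(K_n(p)-1)\,dp$, a standard identity~\cite{AB}. We conclude by dominated convergence.
\end{proof}

We will identify $\kappa$ with the following elementary fact.
\begin{equation}\label{eq:abel}
\text{If }u_n\ge0,\ \sum u_nt^n\xrightarrow[t\uparrow1]{}\infty\text{ and }\theta_n\to\theta,\text{ then }
\frac{\sum\theta_nu_nt^n}{\sum u_nt^n}\xrightarrow[t\uparrow1]{}\theta.
\end{equation}

\begin{rem}\label{rem:mu}
The series $as$ counts maps with a marked vertex, so~\eqref{eq:abel} gives $\kappa(0)=\lim a_cs'/(a_cs'+b_cr')$. From $(1-2r-2s)r'-2rs'=a_c$ we get $r'/s'\to\beta/\alpha$. The density of vertices is thus $\kappa(0)=\alpha a_c/(\alpha a_c+\beta b_c)=\mu$.
\end{rem}

\subsection{Cutting along an interface}

From now on $0<p<1$.

\begin{defn}
For $k,l\ge0$, the \emph{boundary series} are
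\[
G_k=\sum a^{\vv(\mm)}b^{\ff(\mm)-1}p^{\,i(\mm)},\qquad H_l=\sum a^{\vv(\mm)-1}b^{\ff(\mm)}q^{\,j(\mm)}.
\]
The first sum is over maps whose root face has degree $k$, and $i(\mm)$ is the number of distinct edges incident to that face. The second is over maps whose root vertex has degree $l$, and $j(\mm)$ is the number of distinct edges incident to that vertex.
\end{defn}

By planar duality, the exchange $(\alpha,a,p)\leftrightarrow(\beta,b,q)$ fixes $M$ and turns $G_k$ into $H_k$. We call this exchange \emph{duality}.

\begin{prop}\label{prop:T}
With $H_l'=dH_l/dt$, we have
\begin{equation}\label{eq:T}
T(t):=\sum_{n\ge1}M_n\frac{\E K_n(p)-p}{2}\,t^{n+2}=\sum_{k\ge0,\,l\ge1}\frac1{k+l}\binom{k+l}{k}G_k\,(tH_l'-H_l).
\end{equation}
\end{prop}
\begin{proof}
Let $\mm$ be a map with $n\ge1$ edges, each open or closed. An \emph{interface} is a pair $(C,f)$, where $C$ is a cluster and $f$ is a face of the map $C$. Its corners are the corners of $\mm$ at vertices of $C$ that lie in $f$. Every corner of $\mm$ belongs to exactly one interface. Turning around $f$, we pass from a corner to the next either by following an edge of $C$ or by crossing a closed half-edge. If there are $k$ steps of the first kind and $l$ of the second, the interface has $k+l$ corners.

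Consider the interface of the root corner. Let $\mm_1$ be obtained from $\mm$ by erasing everything inside $f$, and let $\mm_2$ be obtained by contracting the complement of $f$ to a vertex. Both maps inherit a root. The root face of $\mm_1$ has degree $k$, and its incident edges are open. The root vertex of $\mm_2$ has degree $l$, and its incident edges are closed. We also record the sequence of the kinds of steps, which is one of $\binom{k+l}{k}$ words.

Conversely, take any two such maps and any such word, with $k+l\ge1$. The word specifies how to attach the half-edges at the root vertex of $\mm_2$ to the corners of the root face of $\mm_1$, and where to put the root. The construction is thus a bijection. It preserves weights, because the edges of $\mm$ are shared out between $\mm_1$ and $\mm_2$, and
\[
\vv(\mm)=\vv(\mm_1)+\vv(\mm_2)-1,\qquad \ff(\mm)=\ff(\mm_1)+\ff(\mm_2)-1.
\]

The contribution of $\mm_2$ to $H_l$ has degree $\ee(\mm_2)+1$ in $t$. So the right side of~\eqref{eq:T} counts percolated maps with an extra factor $\ee(\mm_2)/(k+l)$, which vanishes when $l=0$. The law of $\MM_n$ is invariant under re-rooting at a uniform corner, so we may replace this factor by its average over the $2n$ corners. This average is
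\[
\frac1{2n}\sum_{(C,f)}\#\{\text{edges inside }f\}=\frac1{2n}\sum_C\bigl(n-\ee(C)\bigr),
\]
whose expectation is $(\E K_n(p)-p)/2$.
\end{proof}

\section{Boundary series and their parametrization}\label{sec:cubic}

\subsection{A plane cubic}

Let $G(x)=\sum_{k\ge0}G_kx^{-k-1}$. With $m$ a new variable, let
\[
\Pi(\xi,\eta)=\xi\eta(1-\xi-\eta)-a\xi-b\eta+m.
\]

\begin{lemma}\label{lem:cubic}
Define $\xi,\eta$ by $\eta=pG(x)$ and $x=p(1-\xi)+q\eta$. Then $\Pi(\xi,\eta)=0$ for $m=M(t)$. That is,
\begin{equation}\label{eq:P}
P(x,G):=\Pi\bigl(1-x/p+qG,\ pG\bigr)=0.
\end{equation}
\end{lemma}
\begin{proof}
Write $g_k$ and $g$ for $G_k$ and $G$ at $p=1$. Tutte's deletion of the root edge~\cite{Tutte} gives $g_0=a$, and $g_k=\sum_{i+j=k-2}g_ig_j+b\sum_{j\ge k-1}g_j$ for $k\ge1$. Hence
\[
yg(y)=a+g(y)^2+\frac{M-bg(y)}{y-1},\qquad\text{that is,}\qquad \Pi(1-y,g(y))=0.
\]

In a map with at least one edge, consider the first edge along the root face. If it is a bridge, its deletion leaves two arbitrary maps. Otherwise, it lies on a unique simple cycle made of edges incident to the root face. The map then consists of the part enclosed by this cycle, with an arbitrary map attached at each vertex of the cycle. Therefore
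\[
xG=a+pG^2+S(pG),\qquad yg=a+g^2+S(g).
\]
Here $S(u)$ counts maps whose root face is bounded by a simple cycle, with $u$ marking the length of the cycle, and $a,b$ marking inner vertices and inner faces. In particular $S$ does not depend on $p$.

Since $g(y)=a/y+\cdots$, there is a unique series $y=x/p+O(1)$ such that $g(y)=\eta$. The two equations then give $x=p(y-\eta)+\eta$, so that $y=1-\xi$.
\end{proof}

\begin{rem}\label{rem:poly}
Put $G=F/x$. Then $pP/x$ is a polynomial in $F,1/x,t,m$, equal to $a-F$ at $1/x=0$. So~\eqref{eq:P} has a unique solution that vanishes at $x=\infty$, and it expresses each $G_k$ as a polynomial in $t$ and $m$. By duality the same holds for $H_l$. The counting series are recovered at $m=M(t)$. We denote $\partial/\partial m$ by a dot, and call $(t,m)=(1,m_c)$ the \emph{critical point}.
\end{rem}

\subsection{The cubic at the critical point}

Define
\[
\xi(z)=\lambda\alpha^2\Bigl(1-\frac{\beta}{z(z-\alpha)}\Bigr),\qquad
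\eta(z)=\lambda\beta^2\Bigl(1-\frac{\alpha}{z(z+\beta)}\Bigr).
\]
Then $p(1-\xi(z))+q\eta(z)=x_*+c\,V(z)$, where $x_*=p(1-\lambda\alpha^2)+q\lambda\beta^2$ and
\[
V(z)=\frac p{z-\alpha}+\frac q{z+\beta}-\frac1z=\frac{(p-\beta)z+\alpha\beta}{Z(z)},\qquad Z(z)=z(z-\alpha)(z+\beta).
\]

\begin{lemma}\label{lem:param}
At the critical point, we have $\Pi=0$ and $q\,\partial_\xi\Pi+p\,\partial_\eta\Pi=c^2V'(z)$ along the curve $(\xi(z),\eta(z))$.
\end{lemma}
\begin{proof}
Put $A=\lambda\alpha^2-\xi$ and $B=\lambda\beta^2-\eta$. Then $1-\xi-\eta=\lambda+A+B$, and expanding gives
\[
\Pi=AB(A+B)-\lambda(\beta A-\alpha B)^2.
\]
Along the curve, $A=c\alpha(z+\beta)/Z$ and $B=c\beta(z-\alpha)/Z$. Thus $A+B=cz/Z$ and $\beta A-\alpha B=c\alpha\beta/Z$, so $\Pi=0$. Moreover
\[
\partial_\eta\Pi=-A^2-2AB-2\lambda\alpha(\beta A-\alpha B)=-\frac{c^2\alpha(2z-\alpha)}{z^2(z-\alpha)^2}=-c\,\xi'(z).
\]
Differentiating $\Pi=0$ along the curve then gives $\partial_\xi\Pi=c\,\eta'(z)$, and the second claim follows.
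\end{proof}

From now on, the variables $x$ and $v$ are related by $x=x_*+cv$. Duality extends to them by $(x,v,z)\mapsto(1-x,-v,-z)$. For $v\ne0$, the preimages of $v$ under $V$ are the roots of
\begin{equation}\label{eq:f}
f_v(z)=Z(z)-\frac{(p-\beta)z+\alpha\beta}{v}.
\end{equation}
Since $Z(z)=z^3-\delta z^2-\alpha\beta z$, their sum is $\delta$. For large $v$, we call $z_1,z_2,z_3$ the roots close to $\alpha,0,-\beta$ respectively.

\begin{lemma}\label{lem:branches}
Let $p\ne\beta$. The map $V$ has four critical values $v_-<v_1<v_2<v_+$, and one of $v_1,v_2$ is $0$. Let $\Gamma_-=[v_-,v_1]$ and $\Gamma_+=[v_2,v_+]$.
\begin{itemize}
\item A real number has non-real preimages if and only if it is interior to $\Gamma_-$ or $\Gamma_+$.
\item The function $z_1$ extends holomorphically to $\sphere\setminus\Gamma_-$, and $z_3$ extends holomorphically to $\sphere\setminus\Gamma_+$.
\item For $v$ interior to $\Gamma_-$, we have
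\begin{equation}\label{eq:XYw}
z_3(v)=-w,\quad z_1(v+i0)=X-iY,\qquad w>\beta,\quad Y>0,\quad 2X=w+\delta.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The rational map $V$ has degree $3$, so it has four ramification points, counted with multiplicity. We find them on the real projective line.

On $(0,\alpha)$, the function $V$ is negative and tends to $-\infty$ at both ends, so it has a maximum $v_-<0$. Similarly it has a minimum $v_+>0$ on $(-\beta,0)$. Along the arc from $\alpha$ to $-\beta$ through $\infty$, it goes from $+\infty$ to $-\infty$. It has a local extremum at $z=\infty$, where $V\sim(p-\beta)z^{-2}$, and hence a second one. There can be no other ramification point. So along this arc $V$ decreases to a value $v_1$, increases to a value $v_2$, and decreases again. One of $v_1,v_2$ is $0$, and the last piece lies in $(-\infty,-\beta)$. Every value in $[v_1,v_2]$ has all three of its preimages on the arc, which forces $v_-<v_1$ and $v_2<v_+$. The first item follows.

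The inverse branch $z_1$ extends to the upper and lower half-planes, which contain no critical value. It continues along $(v_1,+\infty)$ through the first piece of the arc, and along $(-\infty,v_-)$ through the decreasing piece of $(0,\alpha)$. An inverse branch avoids ramification points, so $z_1$ is finite. This proves the second item for $z_1$, and duality gives it for $z_3$.

For $v<v_2$, the point $z_3(v)$ is on the last piece of the arc, so $w>\beta$. On the upper half-plane $z_1$ is never real, and $z_1-\alpha\sim p/v$ at infinity. Its imaginary part is therefore negative there, which gives~\eqref{eq:XYw}.
\end{proof}

For $z=X-iY$ as in~\eqref{eq:XYw}, we have $2X+\beta=w+\alpha$, and thus
\begin{equation}\label{eq:Im}
\operatorname{Im}\eta(z)=-\lambda\alpha\beta^2\,\frac{Y(w+\alpha)}{|z|^2|z+\beta|^2}\ne0.
\end{equation}
Let $x_1<x_2$ be the values of $x$ that correspond to $v_1$ and $v_2$.

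\begin{lemma}\label{lem:G}
Let $p\ne\beta$. Then $x_1>0$, and at the critical point we have, for $|x|>x_1$,
\[
G(x)=\frac{\eta(z_1)}p,\qquad \sum_{k\ge1}\frac{\dot G_k}{k}x^{-k}=\frac{z_1-\alpha}{c}.
\]
Moreover, for every $\rho>x_1$, we have $G_k(t,m)=O(\rho^k)$ uniformly in a complex neighbourhood of the critical point.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:param}, the function $\eta(z_1)/p$ solves~\eqref{eq:P}. It vanishes at $x=\infty$, so its expansion there is $G$. It is holomorphic outside the segment $x_*+c\Gamma_-$, because $V(z_1)=v$ prevents $z_1$ from taking the values $0$ and $-\beta$.

Let $\{|x|>\rho_0\}$ be the domain of convergence of $G$. The series is real on the real axis, so by~\eqref{eq:Im} the segment lies in $[-\rho_0,\rho_0]$. The coefficients $G_k$ are non-negative by Lemma~\ref{lem:M}, so Pringsheim's theorem shows that $\rho_0$ belongs to the segment. Hence $x_1=\rho_0>0$.

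Lemma~\ref{lem:param} gives $\partial_GP=c^2V'(z_1)$, which is non-zero for finite $x$ outside the segment. Therefore $\dot G=-1/\partial_GP=-c^{-1}dz_1/dx$. Integrating from $x=\infty$, with $\dot G_0=0$, yields the second formula.

Finally, together with Remark~\ref{rem:poly}, this shows that $F=xG$ is a simple root of its equation on the whole compact set $\{|x|\ge\rho\}\cup\{\infty\}$. By the implicit function theorem, it remains holomorphic and uniformly bounded on this set when $(t,m)$ is close to $(1,m_c)$. Cauchy's inequalities give the bound.
\end{proof}

\section{The main formula}\label{sec:main}

\subsection{The cluster density as an integral}

For a function $h$ of $v$, we write $\av{h}=\frac1{2\pi i}\oint h\,dv$. The contour turns once counterclockwise around $\Gamma_-$ and leaves $\Gamma_+$ outside.

\begin{theo}\label{theo:main}
For $p\in(0,1)\setminus\{\beta\}$, with $w$ and $z=X-iY$ as in~\eqref{eq:XYw},
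\begin{equation}\label{eq:main}
\kappa(p)=-\frac2p\av{\eta(z_1)(z_3+\beta)}
=\frac{2\lambda\alpha\beta^2}{\pi p}\int_{\Gamma_-}\frac{Y(w+\alpha)(w-\beta)}{|z|^2|z+\beta|^2}\,dv.
\end{equation}
\end{theo}
\begin{proof}
Choose $x_1<\rho_1<\rho_2<x_2$. By Lemma~\ref{lem:G} and its dual, we have $0<x_1<x_2<1$, and $G_k=O(\rho_1^k)$ and $H_l=O((1-\rho_2)^l)$ near the critical point. The same bounds hold for the derivatives in $t$ and $m$, on a smaller neighbourhood. Since $\rho_1+1-\rho_2<1$, the series
\[
T_0=\sum_{k\ge0,\,l\ge1}\binom{k+l-1}{k}G_k\frac{t\,\partial_tH_l-H_l}{l},\qquad
T_1=\sum_{k\ge0,\,l\ge1}\binom{k+l-1}{k}G_k\frac{\dot H_l}{l}
\]
are holomorphic functions of $(t,m)$ near $(1,m_c)$. For $t<1$ close to $1$, Proposition~\ref{prop:T} reads
\[
T(t)=T_0(t,M(t))+tM'(t)\,T_1(t,M(t)).
\]
By Lemma~\ref{lem:M}, it follows that $T'(t)/(tM''(t))\to T_1(1,m_c)$ as $t\uparrow1$. On the other hand, the ratio of the coefficients of $t^{n+1}$ in $T'$ and in $tM''$ is $(\E K_n(p)-p)/(2n+2)$, which tends to $\kappa(p)/2$. By~\eqref{eq:abel}, we get $\kappa(p)=2T_1(1,m_c)$.

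Since $(1-x)^{-l}=\sum_k\binom{k+l-1}{k}x^k$, we have at the critical point
\[
T_1=\frac1{2\pi i}\oint_{|x|=\rho_1}G(x)\sum_{l\ge1}\frac{\dot H_l}{l}(1-x)^{-l}\,dx.
\]
By the dual of Lemma~\ref{lem:G}, the inner sum equals $-(z_3+\beta)/c$. With $dx=c\,dv$, this gives the first expression in~\eqref{eq:main}.

Now shrink the contour onto $\Gamma_-$. Near this segment $z_3$ is holomorphic and $\eta(z_1)$ is bounded. For an integrand $h$ that commutes with complex conjugation, $\av{h}=-\frac1\pi\int_{\Gamma_-}\operatorname{Im}h(v+i0)\,dv$. The second expression thus follows from~\eqref{eq:Im}.
\end{proof}

\subsection{Relation with earlier work}

Cutting a decorated map along interfaces is a standard tool, used by Borot, Bouttier and Guitter~\cite{BBG} for loop and Potts models. The bijection behind Proposition~\ref{prop:T} is a version for bond percolation of the necklace decomposition of triangulations in~\cite{CK,BCM}. M\'enard~\cite{Menard} combined that decomposition with rational parametrizations and integral formulas to compute the site percolation probability on the infinite triangulation, and Section~\ref{sec:cubic} is in the same spirit. Here each interface is weighted by the number of edges on its closed side, which turns a count of interfaces into a count of clusters.

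The expected number of clusters is also a derivative, with respect to the number of colours, of the Potts generating function of maps. This is Kazakov's point of view~\cite{Kazakov}. That generating function is characterized by a differential system of Bernardi and Bousquet-M\'elou~\cite{BBM}, which we do not use.

\section{Exact results}\label{sec:exact}

Together with Lemma~\ref{lem:lln}, the three propositions of this section prove Theorem~\ref{theo:intro}.

\subsection{The length of the minimum spanning tree}

\begin{prop}\label{prop:mst}
The integral $\ell=\int_0^1\kappa(p)\,dp$ is given by~\eqref{eq:constant}.
\end{prop}
\begin{proof}
We integrate~\eqref{eq:main} over $p$, and take $(w,Y)$ as new variables in place of $(p,v)$.

\smallskip\noindent\textbf{Change of variables.}
Let $w>\beta$ and $Y>0$. Set $X=(w+\delta)/2$ and $f(y)=(y+w)((y-X)^2+Y^2)$. The polynomial $f-Z$ has degree at most $1$, and $f$ is positive at $0$, $\alpha$ and $-\beta$. By~\eqref{eq:f}, there is a unique pair $(p,v)$ such that $f=f_v$, and it satisfies
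\[
v=-\frac{\alpha\beta}{f(0)}<0,\qquad p=\frac{\beta f(\alpha)}{f(0)}>0,\qquad 1-p=\frac{\alpha f(-\beta)}{f(0)}>0.
\]
If $p\ne\beta$, then $v$ is interior to $\Gamma_-$ by Lemma~\ref{lem:branches}. Up to the null set $p=\beta$, we thus have a bijection between the domain of integration and the quadrant $w>\beta$, $Y>0$.

Put $z=X-iY$ and $N=|z|^2$. Then
\[
f(0)=Nw,\qquad f(\alpha)=(w+\alpha)|z-\alpha|^2=(w+\alpha)\bigl(N-\alpha(w-\beta)\bigr).
\]
The Jacobian of $(f(0),f(\alpha))$ with respect to $(N,w)$ is $-\alpha(N+w(2w+\delta))$, that is, $-\alpha|z+w|^2$. Hence
\[
\frac{dp\,dv}{p}=\frac{\alpha\beta}{f(0)^2f(\alpha)}\cdot\alpha|z+w|^2\cdot2Y\,dY\,dw,
\]
and we arrive at the integral of a positive rational function:
\begin{equation}\label{eq:double}
\ell=\frac{4\lambda\alpha^3\beta^3}{\pi}\int_\beta^\infty\frac{w-\beta}{w^2}\int_0^\infty\frac{Y^2\,|z+w|^2}{|z|^6\,|z-\alpha|^2\,|z+\beta|^2}\,dY\,dw.
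\end{equation}

\smallskip\noindent\textbf{The inner integral.}
We split the integrand by means of
\[
w|z+w|^2=(2w-\beta)(w+\alpha)\,|z+\beta|^2-(2w+\alpha)(w-\beta)\,|z-\alpha|^2.
\]
For $d\ge0$, we have $\int_0^\infty\frac{Y^2\,dY}{(X^2+Y^2)(d^2+Y^2)}=\frac{\pi}{2(X+d)}$. Two differentiations with respect to $X^2$ give
\[
\frac1\pi\int_0^\infty\frac{Y^2\,dY}{(X^2+Y^2)^3(d^2+Y^2)}=\frac{2X+(X+d)}{2\,(2X)^3(X+d)^3}.
\]
We apply this with $d=|X-\alpha|$ and with $d=X+\beta$. Set
\[
u=w+\alpha\in(1,\infty),\qquad R=(u-\alpha)(u-\beta),\qquad \sigma=\max(\alpha,u-1).
\]
Then $2X=u-\beta$, and the two values of $X+d$ are $\sigma$ and $u$. So~\eqref{eq:double} becomes $\ell=2\lambda\alpha^3\beta^3\int_1^\infty(u-1)\Phi\,du$, where
\[
\Phi=\frac1{R^3}\left(\frac{u(2u-1-\alpha)(u-\beta+\sigma)}{\sigma^3}-\frac{(u-1)(2u-\alpha)(2u-\beta)}{u^3}\right).
\]

\smallskip\noindent\textbf{The outer integral.}
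Let $W(y)=(2u-1)R+y\bigl((2u-1)^2-R\bigr)-y^3$. Expanding with $R=u^2-u+\alpha\beta$, one checks that the first numerator in $\Phi$ is $W(\sigma)$, both for $\sigma=\alpha$ and for $\sigma=u-1$. The second numerator is $W(u)$. Since $R'=2u-1$, this means that $\Phi=-\Psi'$, where
\[
\Psi=\frac{2u-1}{2R^2}\Bigl(\frac1{\sigma^2}-\frac1{u^2}\Bigr)+\frac{\mathbf 1_{u<1+\alpha}}{\alpha^3}\Bigl(\frac1R-\frac1{2\alpha}\Bigr).
\]
The function $\Psi$ is continuous, because $R=2\alpha$ at $u=1+\alpha$, and it is $O(u^{-6})$ at infinity. Thus $\int_1^\infty(u-1)\Phi\,du=\int_1^\infty\Psi\,du$. Integrating the first term of $\Psi$ by parts, we obtain
\begin{equation}\label{eq:three}
\frac{\ell}{2\lambda\alpha^3\beta^3}=\frac1{2\alpha^2}+\frac1{\alpha^3}\int_1^{1+\alpha}\frac{du}R-\int_{1+\alpha}^\infty\frac{du}{(u-1)^3R}+\int_1^\infty\frac{du}{u^3R}.
\end{equation}
The right side is continuous in $\alpha$, so we may assume $\delta\ne0$. We use $\delta/R=\frac1{u-\alpha}-\frac1{u-\beta}$ and
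\[
J(y):=\int_1^\infty\frac{du}{u^3(u-y)}=-\frac{\log(1-y)+y+y^2/2}{y^3}.
\]
After multiplication by $\delta$, the three integrals in~\eqref{eq:three} are respectively
\[
-\log(2\beta),\qquad \alpha^{-3}\bigl(J(-\beta/\alpha)-J(-1)\bigr),\qquad J(\alpha)-J(\beta).
\]
The terms in $\log2$ cancel, and what remains is
\[
\frac{\ell}{2\lambda}=\frac{\alpha\beta^3}2+\frac{\beta(1+\alpha)}2+\alpha\beta+\frac{\alpha^2\beta^2}2+2\,\frac{\alpha^3\log\alpha-\beta^3\log\beta}{\delta}.
\]
The first four terms add up to $\frac12\beta^2(1+\alpha)+2\alpha\beta$, which gives~\eqref{eq:constant}. At $\alpha=\frac12$, the value is $\frac14+\frac83\bigl(\frac12-\frac34\log2\bigr)=\frac{19}{12}-2\log2$.
\end{proof}

\subsection{The number of clusters}

Write $\varepsilon=p-\beta$ and $\tau=\alpha\beta$. The discriminant of the cubic polynomial $vf_v$ is $vQ(v)$, where
\[
Q(v)=4(\tau v+\varepsilon)^3+\delta^2v(\tau v+\varepsilon)^2-18\delta\tau v(\tau v+\varepsilon)-4\delta^3\tau v^2-27\tau^2v.
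\]

\begin{prop}\label{prop:kappa}
For $0<p<1$,
\begin{equation}\label{eq:kappa}
\kappa(p)=\frac{p^2}{3q}+\frac{\delta\mu}{3\alpha}+\frac{(\beta-p)\,I(p)}{6(1-\tau)pq},\qquad
I(p)=\frac1\pi\int_{-\infty}^0\sqrt{\frac{\max(Q(v),0)}{|v|}}\,dv.
\end{equation}
\end{prop}
\begin{proof}
As $\kappa$ is continuous and $I$ is locally bounded, we may assume $p\ne\beta$. We evaluate the contour integral in~\eqref{eq:main}. Polynomials in $v$ and $z_3$ contribute $0$, and a polynomial in $v$ and $z_1$ contributes its coefficient of $1/v$ at infinity. From $V(z_1)=v$, we get $z_1=\alpha+p/v+p(q-1/\alpha)/v^2+O(v^{-3})$. Hence, for $h$ a polynomial,
\begin{equation}\label{eq:res}
\av{h(z_1)}=p\,h'(\alpha),\qquad \av{v\,h(z_1)}=p(q-1/\alpha)\,h'(\alpha)+\tfrac12p^2h''(\alpha).
\end{equation}
In the same way, $\av{\eta(z_1)}=p\,\eta'(\alpha)=p\mu/(2\alpha)$.

The equation $f_v(z)=0$ gives $\tau/z=v(z-\alpha)(z+\beta)-\varepsilon$ and $q\beta/(z+\beta)=vz(z-\alpha)-\varepsilon$. Since $\eta(z)=\lambda\beta^2-\lambda\tau\bigl(\frac1z-\frac1{z+\beta}\bigr)$, it follows that
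\[
\eta(z_1)=-\frac{\lambda v}q\bigl((\beta-p)(z_1^2-\delta z_1)+\tau z_1\bigr)+(\text{a polynomial in }v).
\]
With $U_1=\av{vz_1z_3}$ and $U_2=\av{v(z_1^2-\delta z_1)z_3}$, we thus have
\begin{equation}\label{eq:U}
\kappa(p)=-\frac{\beta\mu}\alpha+\frac{\tau U_1+(\beta-p)U_2}{(1-\tau)pq}.
\end{equation}

Dividing $f_v(z_1)-f_v(z_3)=0$ by $z_1-z_3$ gives $z_1^2+z_1z_3+z_3^2-\delta(z_1+z_3)=\tau+\varepsilon/v$. By~\eqref{eq:res}, $U_1=-\av{v(z_1^2-\delta z_1)}=p\beta/\alpha$.

To find $U_2$, consider
\[
D=v(z_1-z_2)(z_1-z_3)(z_3-z_2)=\bigl(vZ'(z_1)-\varepsilon\bigr)(2z_3+z_1-\delta).
\]
We have $D^2=Q(v)/v$, and for $v<0$ this is negative exactly in the interior of $\Gamma_-$. On the upper side of $\Gamma_-$, \eqref{eq:XYw} gives $D=2ivY|z+w|^2=-i|D|$. Since $D=O(|v|^{-1/2})$ near $0$, shrinking the contour yields $\av{D}=I(p)$. On the other hand, the second expression of $D$ and~\eqref{eq:res} give
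\begin{align*}
\av{D}&=6U_2+2\delta U_1+\av{(vZ'(z_1)-\varepsilon)(z_1-\delta)}\\
&=6U_2+2\delta U_1+2(1-\tau)\,p\,(p-\mu/\alpha).
\end{align*}
Substituting in~\eqref{eq:U}, we find the term in $I(p)$ of~\eqref{eq:kappa}, together with
\[
-\frac{\beta\mu}\alpha+\frac{\beta^2}{(1-\tau)q}+\frac{\beta-p}{3q}\Bigl(\frac\mu\alpha-p-\frac{\delta\beta}{\alpha(1-\tau)}\Bigr)=\frac{p^2}{3q}+\frac{\delta\mu}{3\alpha}.\qedhere
\]
\end{proof}

\begin{rem}
For uniform maps, the substitution $v=-2u$ turns~\eqref{eq:kappa} into
\[
\kappa(p)=\frac{p^2}{3q}+\frac{1-2p}{18\pi pq}\int_0^\infty\sqrt{\max\Bigl(27-\frac{4(u+1-2p)^3}{u},\,0\Bigr)}\;du.
\]
\end{rem}

\subsection{The singularity}

\begin{prop}\label{prop:sing}
The function $\kappa$ is analytic on $(0,\beta)$ and on $(\beta,1)$. There are functions $\kappa_0,\kappa_1$, analytic near $\beta$, such that
\[
\kappa(p)=\kappa_0(p)+\kappa_1(p)\,(p-\beta)^4\log|p-\beta|,\qquad \kappa_1(\beta)=\frac1{3\sqrt3\,\pi\,\tau^2(1-\tau)}.
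\]
In particular, $\kappa$ is of class $C^3$ on $(0,1)$ and has no fourth derivative at $\beta$.
\end{prop}
\begin{proof}
For $p\ne\beta$, we have $I(p)=\av{D}$ with $D^2=Q/v$. The contour avoids the zeros of $vQ$ and can be kept fixed when $p$ varies slightly. So $I$ is analytic there.

The cubic $Q$ has leading coefficient $\tau^2$ and constant term $4\varepsilon^3$. At $\varepsilon=0$, its roots are $0$ and two real numbers with product $-27$. For small $\varepsilon$, its roots $v_-<v_0<v_+$ are therefore analytic in $\varepsilon$, and
\[
v_0=\frac{4\varepsilon^3}{27\tau^2}\bigl(1+O(\varepsilon)\bigr).
\]
Let $\psi(v)=\tau\sqrt{(v-v_-)(v_+-v)}$. Fix $\rho>0$ small enough that $\psi$ is holomorphic in $(v,\varepsilon)$ for $|v|<3\rho$ and $\varepsilon$ small. For real $\varepsilon\ne0$,
\[
\pi I(p)=\int_{v_-}^{\min(0,v_0)}\frac{(v_0-v)\,\psi(v)}{\sqrt{v(v-v_0)}}\,dv.
\]

Put $v(y)=v_0/2-y-v_0^2/(16y)$. Then $v(|v_0|/4)=\min(0,v_0)$, and for $y>|v_0|/4$ we have $dv/\sqrt{v(v-v_0)}=-dy/y$. The part of the integral between $v_-$ and $v(\rho)$ is analytic in $\varepsilon$, as is seen by mapping this interval affinely onto $[0,1]$. The remaining part is
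\[
\int_{|v_0|/4}^\rho h(y)\frac{dy}y,\qquad h(y)=\bigl(v_0-v(y)\bigr)\,\psi(v(y)).
\]
The function $h$ is holomorphic on the annulus $v_0^2/(32\rho)\le|y|\le2\rho$, and invariant under $y\mapsto v_0^2/(16y)$. Let $h_j$ be its Laurent coefficients, and let $\Lambda(y)=\sum_{j\ge1}h_jy^j/j$. Cauchy's formula on $|y|=2\rho$ shows that $h_0$ is analytic in $\varepsilon$ near $0$, and that $\Lambda$ is analytic in $(y,\varepsilon)$ for $|y|<2\rho$. By the invariance, $h_0\log y+\Lambda(y)-\Lambda(v_0^2/(16y))$ is a primitive of $h(y)/y$. The remaining part thus equals
\[
h_0\log\frac{4\rho}{|v_0|}+\Lambda(\rho)-\Lambda\Bigl(\frac{v_0^2}{16\rho}\Bigr).
\]
So $\pi I(p)+3h_0\log|\varepsilon|$ extends analytically to $\varepsilon=0$.

Finally, $h_0$ is the mean of $h$ on the circle $|y|=|v_0|/4$. On this circle, $v(y)$ stays between $0$ and $v_0$ and has mean $v_0/2$. Hence
\[
h_0=\frac{v_0}2\psi(0)+O(v_0^2)=\frac{2\varepsilon^3}{3\sqrt3\,\tau}\bigl(1+O(\varepsilon)\bigr).
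\]
It remains to substitute in~\eqref{eq:kappa}, where $pq=\tau$ at $p=\beta$.
\end{proof}

\begin{rem}
For uniform maps, $\beta=1/2$ is the bond percolation threshold of $\MM_\infty$, by a theorem of M\'enard and Nolin~\cite{MN}. So the hypothesis of Sykes and Essam holds for this random lattice, and the singularity has the form found by Kazakov.
\end{rem}

\section{Final remarks}\label{sec:final}

\subsection{Two checks}
The edges outside the minimum spanning tree of a map form the minimum spanning tree of the dual map, for the complementary lengths. This forces $\ell(\nu)-\ell(1/\nu)=\mu-\frac12$, a relation that was not used in the evaluation of~\eqref{eq:double}. Formula~\eqref{eq:constant} satisfies it, since its second term is symmetric in $\alpha,\beta$ and duality changes $\mu$ into $1-\mu$.

Formula~\eqref{eq:kappa} gives $\kappa(\beta)=\alpha\beta^2/(1-\alpha\beta)$, which is $1/6$ for uniform maps. This agrees with the density of $1/3$ interface per edge in Sheffield's encoding of critical percolation on maps~\cite{Sheffield}.

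\subsection{Other distributions of lengths}
Let $\phi$ be an increasing $C^1$ function on $[0,1]$ with $\phi(0)=0$, and replace each length $U$ by $\phi(U)$. The tree does not change, and its length becomes $\int_0^1(K_n(p)-1)\phi'(p)\,dp$. The limit per edge is then $\int_0^1\kappa(p)\phi'(p)\,dp$, with $\kappa$ given by~\eqref{eq:kappa}.

\subsection{Limitations}
The proof relies on summing over all maps, and says nothing about the constant of a fixed lattice such as $\mathbb Z^2$. We have not treated maps with prescribed degrees, which include the two families considered by Kazakov. For these, the closed side of an interface is no longer dual to the open side. Simple planar graphs and the fluctuations of $L_n$ are also left open.

\end{document}
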